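# The Identity Problem is undecidable in SL₃(ℤ) and in SL₂(ℤ[1/p])

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Identity Problem asks whether some nonempty product of given matrices is the identity matrix. It is decidable in $\mathrm{SL}_2(\mathbb Z)$ and undecidable in $\mathrm{SL}_4(\mathbb Z)$. The cases of $3\times3$ integer matrices and of $2\times2$ rational matrices have been open. We prove that both are undecidable. Consequently, for $n\ge2$ and a subring $R\subseteq\mathbb Q$, the Identity, Group, Semigroup Membership, Semigroup Intersection and Rational Subset Membership problems are decidable in $\mathrm{SL}_n(R)$ only when $(n,R)=(2,\mathbb Z)$. We also show that Semigroup Membership is undecidable in $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$.

## 1. Introduction

For a finite subset $\mathcal G$ of a matrix group, let $\langle\mathcal G\rangle$ be the set of nonempty products of elements of $\mathcal G$. We consider five decision problems.

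- **Identity Problem:** is $I\in\langle\mathcal G\rangle$?
- **Group Problem:** is $\langle\mathcal G\rangle$ a group?
- **Semigroup Membership:** is a given matrix in $\langle\mathcal G\rangle$?
- **Semigroup Intersection:** do $\langle\mathcal G\rangle$ and $\langle\mathcal H\rangle$ meet?
- **Rational Subset Membership:** is a given matrix the product along an accepting path of a given matrix-labelled finite automaton?

### Previous results

The Identity Problem appears in [BCK] and [CK]. It is decidable for $2\times2$ integer matrices (Choffrut and Karhumäki [CK]) and is NP-complete in $\mathrm{SL}_2(\mathbb Z)$ [BHP]. Bell and Potapov [BP] proved it undecidable in $\mathrm{SL}_4(\mathbb Z)$ and left dimension three open. Like Mihailova's theorem on subgroup membership [Mih], their proof uses a direct product of two free groups.

That method is unavailable in lower dimensions. Even a direct product of two free monoids of rank two does not embed in the $2\times2$ complex matrices [CHK] or in $\mathrm{SL}_3(\mathbb Z)$ [KNP]. Ko, Niskanen and Potapov regarded the latter fact as strong evidence for decidability in $\mathrm{SL}_3(\mathbb Z)$.

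The Identity Problem is known to be decidable in the Heisenberg group [KNP], in $\mathbb Z\wr\mathbb Z$ [D1], and in the subgroup $\mathrm{SA}_2(\mathbb Z)=\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ of $\mathrm{SL}_3(\mathbb Z)$ [D2]. It is also decidable in finitely generated metabelian groups [D4] and in virtually solvable matrix groups over $\overline{\mathbb Q}$ [BD]. Partial decidability results for membership in $\mathrm{GL}_2(\mathbb Q)$ are in [PS, DPS]. Dong's survey [D3, §3] lists all five problems as open for both $\mathrm{SL}_3(\mathbb Z)$ and $\mathrm{GL}_2(\mathbb Q)$. It also lists Semigroup Membership as open for $\mathrm{SA}_2(\mathbb Z)$.

The closest undecidability results we know concern other problems. Halava and Niskanen [HN] treat a variant of the Identity Problem for $3\times3$ rational matrices with integrality tests during the computation. Mortality, that is, membership of the zero matrix, is undecidable for $3\times3$ integer matrices [Pat]. Quartz, Shevchenko, De Sterck and Liu [QSDL] recently proved it undecidable for $2\times2$ integer matrices, by way of point-to-point reachability on the projective line.

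### New results

**Theorem A.** *The Identity Problem is undecidable in $\mathrm{SL}_3(\mathbb Z)$. In fact, there is a finite set $\mathcal G\subset\mathrm{SL}_3(\mathbb Z)$ such that no algorithm decides, given $g\in\mathrm{SL}_3(\mathbb Z)$, whether $I\in\langle\mathcal G\cup\{g\}\rangle$.*

**Theorem B.** *For every prime $p$, the Identity Problem is undecidable in $\mathrm{SL}_2(\mathbb Z[1/p])$.*

Thus the Identity Problem is decidable for $n\times n$ integer matrices exactly when $n\le2$. For rational matrices it is undecidable for every $n\ge2$.

**Corollary C.** *Let $n\ge2$ and let $R$ be a subring of $\mathbb Q$. Each of the five problems above is decidable in $\mathrm{SL}_n(R)$ if and only if $n=2$ and $R=\mathbb Z$.*

*Proof.* All five problems reduce to Rational Subset Membership, which is decidable in $\mathrm{SL}_2(\mathbb Z)$ [CK; D3, §1 and §3.1]. Every other $\mathrm{SL}_n(R)$ contains $\mathrm{SL}_3(\mathbb Z)$ or some $\mathrm{SL}_2(\mathbb Z[1/p])$. The Identity Problem is a special case of the last three problems. It also reduces to the Group Problem, since $I\in\langle\mathcal G\rangle$ if and only if $\langle\mathcal H\rangle$ is a group for some nonempty $\mathcal H\subseteq\mathcal G$ [BP]. ∎

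**Theorem D.** *The group $\mathrm{SA}_2(\mathbb Z)$ has a finitely generated subsemigroup with undecidable membership.*

### Method and credit

In both dimensions we build a finite matrix-labelled graph. If a machine halts, some path has label $I$. If it does not halt, the label of *every* nonempty path moves a fixed set of directions off itself. A ping-pong argument then replaces the graph by a finite set of generators (§2). Encoding automaton states by conjugation is standard in free products [LS, GN]. Our version needs no free product, only an estimate for individual paths.

In dimension three, we view walks along a hyperbolic matrix as writing Laurent polynomials, as walks do in $\mathbb Z\wr\mathbb Z$ [D1]. Galois conjugation reverses such a polynomial. Two reversals about different centres give a shift of unbounded length, which suffices to check a computation (§3).

In dimension two, we first simulate a counter machine on the projective line (§4.1–4.2). This simulation uses the same principles as [QSDL]: a counter is a gap in a $p$-adic expansion, a wrong step is irreversible, and a spare factor $5$ makes the updates contractions. We give a self-contained version, because we need it for every prime and need precise control of failing runs. The further step is to pass from the orbit of one point to a matrix identity, while excluding all accidental identities (§4.3).

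Theorems A, B and D use only textbook facts: undecidability of halting for Turing machines and two-counter machines [Min], closure properties of regular languages, and the classical ping-pong lemma.

## 2. From labelled graphs to semigroups

Let a group $G$ act on the right on a set. Suppose we have subsets $P,P',Q$ of that set and an element $T\in G$ with

$$P\subsetneq P',\qquad P'\cap Q=\emptyset,\qquad QT^k\subseteq P\quad\text{for all }k\ne0. \tag{2.1}$$

Consider a finite directed graph with vertices $0,\dots,M$ and at least one edge. Loops and parallel edges are allowed. Each edge $e$ has a label $h(e)\in G$, and a path $e_1\cdots e_n$ has label $h(e_1)\cdots h(e_n)$. Put

$$\mathcal G=\{T^{\sigma}h(e)T^{-\tau}: e\text{ an edge from }\sigma\text{ to }\tau\}\cup\{T^{M+1}\}.$$

**Lemma 2.1.**

(a) *If some nonempty path from $0$ to $M$ has label $1$, then $1\in\langle\mathcal G\rangle$.*

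(b) *If $P'h\subseteq Q$ for the label $h$ of every nonempty path, then $1\notin\langle\mathcal G\rangle$.*

*Proof.* (a) The generators along the path multiply to $T^{-M}$, and $(T^{-M})^{M+1}(T^{M+1})^M=1$.

(b) The set $P'$ is nonempty, hence so is $Q$. By (2.1), $T$ has infinite order. So a nonempty word in $\mathcal G$ with value $1$ must contain an edge generator.

Read such a word cyclically. Let $e,e'$ be consecutive edges in it, separated by $j\ge0$ copies of $T^{M+1}$. If $e$ ends at $\tau$ and $e'$ starts at $\sigma$, the power of $T$ between $h(e)$ and $h(e')$ has exponent $\sigma-\tau+j(M+1)$. This vanishes only if $j=0$ and $\sigma=\tau$.

If all these exponents vanish, the word is conjugate to the label of a nonempty closed path. That label maps $P'$ into $Q$, so it is not $1$.

Otherwise the word is conjugate to $h_1T^{k_1}\cdots h_rT^{k_r}$, where $r\ge1$, each $k_i\neq0$, and each $h_i$ labels a nonempty path. This element maps $P'$ into its proper subset $P$, so it is not $1$. ∎

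## 3. Dimension three

### 3.1 A shift equation

Let $\Sigma=\{0,\dots,s\}$. To a word $x=x_0\cdots x_{n-1}$ over $\Sigma$ associate the polynomial $x(t)=\sum x_it^i$. A pair of words of equal length is regarded as a word over $\Sigma\times\Sigma$.

Given $\mathcal R\subseteq(\Sigma\times\Sigma)^*$, call $w\in\Sigma^*$ *solvable* if

$$x(t)=w(t)+t^{2k}y(t)\qquad\text{for some }(x,y)\in\mathcal R\text{ and some integer }k\ge0. \tag{3.1}$$

**Lemma 3.1.** *There are $s\geq 1$ and a regular language $\mathcal R$ for which solvability is undecidable.*

*Proof.* Fix a deterministic Turing machine with a one-way infinite tape and an undecidable halting set, whose initial state is not halting. Write a configuration as a word of tape cells, with the state attached to the scanned cell. Trailing blanks may be added freely.

Number the symbols so that the blank is $0$ and a new separator $\#$ is the largest symbol $s$. Let $\mathcal R$ consist of the pairs

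$$x=\#c_0\,\#c_1\cdots\#c_{r-1}\,\#c_r,\qquad y=\#c_0'\,\#c_1'\cdots\#c_{r-1}'\,0^{|c_r|+1},$$

where $r\ge1$, each $c_i'$ is the successor of the configuration $c_i$, $|c_i'|=|c_i|$, and $c_r$ is halting. Since one step changes only the cells around the head, $\mathcal R$ is regular.

Let $w=\#c$, where $c$ is an initial configuration written without blanks. If the machine halts from $c$, pad all configurations of its run to a common length $2k-1$. Taking $c_i'=c_{i+1}$ gives (3.1).

Conversely, assume (3.1). If $2k<|w|$, the coefficient of $t^{2k}$ on the right exceeds $s$, which is impossible. Hence $x=w\,0^{2k-|w|}\,y$ up to trailing zeros. Splitting at the separators gives $c_0=c$ and $c_{i+1}=c_i'$, up to trailing blanks. So the machine halts from $c$. ∎

Fix such $s$ and $\mathcal R$.

### 3.2 A graph over $\mathrm{SA}_2(\mathbb Z)$

Identify $\mathbb Z^2$ with $\mathcal O=\mathbb Z[\sqrt2]$, and write $\xi\mapsto\bar\xi$ for Galois conjugation. Write $(\xi,L)$ for the matrix $\begin{pmatrix}L&\xi\\0&1\end{pmatrix}\in \mathrm{SA}_2(\mathbb Z)$. Thus $(\xi,L)(\xi',L')=(\xi+L\xi',LL')$.

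Let $\varepsilon=1+\sqrt2$, and fix an odd power $\eta>4s$ of $\varepsilon$. Both have norm $-1$. Put $\lambda=\varepsilon^{2N}$, where the large integer $N$ will be chosen later. Then $\bar\lambda=\lambda^{-1}$. Define $\mathbb Z$-linear maps of $\mathcal O$ by

$$A(\xi)=\lambda\xi,\qquad B(\xi)=\varepsilon\xi+\sqrt2\,\bar\xi,\qquad C(\xi)=\eta\xi+\sqrt2\,\bar\xi.$$

In the real coordinates $(\xi,\bar\xi)$, their matrices are

$$\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad\begin{pmatrix}\varepsilon&\sqrt2\\-\sqrt2&-\varepsilon^{-1}\end{pmatrix},\qquad\begin{pmatrix}\eta&\sqrt2\\-\sqrt2&-\eta^{-1}\end{pmatrix}.$$

So all three lie in $\mathrm{SL}_2(\mathbb Z)$. Put $A_B=BAB^{-1}$ and $A_C=CAC^{-1}$. The eigenlines of $A,A_B,A_C$ have slopes

$$0,\quad\infty,\quad-\frac{\sqrt2}{\varepsilon},\quad-\frac1{\sqrt2\,\varepsilon},\quad-\frac{\sqrt2}{\eta},\quad-\frac1{\sqrt2\,\eta}.$$

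These are distinct, because $\eta/\varepsilon\ge\varepsilon^2>2$.

We use the classical ping-pong fact that if $r$ hyperbolic elements of $\mathrm{SL}_2(\mathbb R)$ have $2r$ distinct eigenlines, then their $N$-th powers freely generate a free group for all large $N$. In particular, $A,A_B,A_C$ are free generators for large $N$.

For $w\in\Sigma^*$, define a labelled graph $\Gamma_w$ as follows. Start with a finite automaton for $\mathcal R$ with initial state $q_0$. Label each transition reading $(a,b)\in\Sigma\times\Sigma$ by $(\eta a-\varepsilon b,A)$. Add vertices $q_1,\dots,q_7$ with the following loops.

| Vertex | Loop labels |
|---|---|
| $q_1$ | $(0,A^{-1})$ |
| $q_2$ | $(B(a),A_B)$ for $a\in\Sigma$ |
| $q_3$ | $(0,A_B^{-1})$ |
| $q_4$ | $(0,A)$ |
| $q_5$ | $(-C(a),A_C)$ for $a\in\Sigma$ |
| $q_6$ | $(0,A_C^{-1})$ |
| $q_7$ | $(0,A^{-1})$ |

Add identity-labelled edges from every accepting state to $q_1$, and from $q_i$ to $q_{i+1}$ for $1\le i\le6$. Finally, add a vertex $f$ and an edge $q_7\to f$ labelled $(-\eta\,w(\lambda),I)$. Only this last label depends on $w$.

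The linear part of any nonempty closed path is a nonzero power of $A$, $A_B$ or $A_C$. In particular, it is not $I$.

**Lemma 3.2.** *For all sufficiently large $N$, the following holds for every $w$: some path from $q_0$ to $f$ has label $I$ if and only if $w$ is solvable.*

*Proof.* A path from $q_0$ to $f$ reads a pair $(x,y)\in\mathcal R$, a word $U$ at $q_2$, and a word $V$ at $q_5$. Its linear part is

$$A^aA_B^bA^kA_C^cA^{-k'},\qquad a,b,c\in\mathbb Z,\quad k,k'\ge0.$$

By freeness, this is $I$ exactly when $b=c=0$ and $k'=a+k$. In that case the translation part is

$$\eta x(\lambda)-\varepsilon y(\lambda)+\lambda^aB(U(\lambda))-\lambda^{a+k}C(V(\lambda))-\eta w(\lambda).$$

This equals $\Phi(\lambda)$, where

$$\Phi(t)=\eta\big(x(t)-w(t)-t^{a+k}V(t)\big)+\varepsilon\big(t^aU(t)-y(t)\big)+\sqrt2\,t^a\big(U(t^{-1})-t^kV(t^{-1})\big).$$

Each coefficient of $\Phi$ has the form $\eta d_1+\varepsilon d_2+\sqrt2\,d_3$, with integers $|d_1|\le2s$ and $|d_2|,|d_3|\le s$. These numbers form a fixed finite set. For large $\lambda$, the top term of a nonzero Laurent polynomial with such coefficients dominates the sum of the others. Hence, for large $N$, the equation $\Phi(\lambda)=0$ implies $\Phi=0$.

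Moreover, $\eta d_1+\varepsilon d_2+\sqrt2\,d_3=0$ forces $d_1=0$, since $|\varepsilon d_2+\sqrt2\,d_3|<4s<\eta$. Irrationality of $\sqrt2$ then gives $d_2=d_3=0$. So $\Phi=0$ is equivalent to

$$x=w+t^{a+k}V,\qquad y=t^aU,\qquad V=t^kU.$$

These equations imply (3.1).

Conversely, given (3.1), take $U=y$ and $V=0^ky$. Choose the numbers of loops so that $a=b=c=0$ and $k'=k$. The resulting path has label $I$. ∎

### 3.3 All path labels have bounded coefficients

Consider a family of real matrices or vectors of a fixed size, depending on $N$ and possibly on other data. Call it *tame* if there is a single finite set $\mathcal F$ such that every member is a finite sum $\sum_{j\in\mathbb Z}\lambda^jF_j$ with all $F_j\in\mathcal F$. Call it *short* if, in addition, the number of nonzero terms is bounded.

A sum of two tame families is tame. A product of a short family and a tame family is tame. A product of two short families is short.

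**Lemma 3.3.** *As $N$, $w$ and a path in $\Gamma_w$ vary, the linear part of the label is short and its translation part is tame.*

*Proof.* Let $D$ be one of $A^{\pm1},A_B^{\pm1},A_C^{\pm1}$. Then $D^i=\lambda^i\pi+\lambda^{-i}\pi'$, where the spectral projections $\pi,\pi'$ do not depend on $N$. Consider the elements

$$(\xi_0,D)\cdots(\xi_{n-1},D)=\Big(\sum_{i<n}D^i\xi_i,\ D^n\Big),$$

with the $\xi_i$ in a fixed finite set. They have short linear part and tame translation part. The same is true of the last edge label, since $\eta w(\lambda)=\sum_i A^i(\eta w_i)$.

Every path label is a product of at most nine such elements. The claim follows from the multiplication rule and the closure properties above. ∎

### 3.4 Proof of Theorem A

**Relabelling.** Number the vertices $0,\dots,M$, with $q_0=0$ and $f=M$. Put $\kappa_\sigma=\sigma$ for $\sigma<M$, and $\kappa_M=0$. For a path from $\sigma$ to $\tau$ with label $(\xi,L)$, define a new label

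$$h=(\kappa_\sigma,I)\,(M\xi,L)\,(-\kappa_\tau,I).$$

New labels multiply along paths, so this is a relabelling of the edges.

We have $h=I$ exactly when $L=I$ and $M\xi=\kappa_\tau-\kappa_\sigma$. Since $|\kappa_\tau-\kappa_\sigma|<M$, the second condition says that $\xi=0$ and $\kappa_\sigma=\kappa_\tau$. Nonempty closed paths have $L\ne I$, and no edge leaves $f$. For large $N$, Lemma 3.2 therefore gives the following.

- If $w$ is solvable, some path from $0$ to $M$ has new label $I$.
- If $w$ is not solvable, no nonempty path has new label $I$.

**A matrix coefficient that detects every nontrivial label.** We use Euclidean norms and operator norms. By Lemma 3.3, the family of all $h-I$ is tame. Its finite coefficient set $\mathcal F$ is independent of $N$ and $w$, and may be taken to consist of matrices with last row zero.

A nonzero $F\in\mathcal F$ is therefore not scalar, so its real eigenvectors lie in finitely many proper subspaces. Choose a nonzero column $v\in\mathbb Z^3$ outside all these subspaces.

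The rows $u$ with $uv=0$ form a rational plane. For each nonzero $F\in\mathcal F$, those that also satisfy $uFv=0$ form a line in this plane. So we can choose an integer row $u$ with

$$uv=0,\qquad uFv\ne0\quad\text{for all }F\in\mathcal F\setminus\{0\}.$$

Let $\mu>0$ be the least of these values $|uFv|$, and let $K=\max_{F\in\mathcal F}\|F\|$. Now fix $N$ so large that Lemma 3.2 applies and $K\|u\|\|v\|/(\lambda-1)\le\mu/2$.

Let $h\ne I$ be a new path label. Write $h-I=\sum_{j\le J}\lambda^jF_j$ with $F_j\in\mathcal F$ and $F_J\ne0$. Summing geometric series gives

$$|uhv|=|u(h-I)v|\ge\tfrac12\mu\lambda^J,\qquad\|h-I\|\le2K\lambda^J.$$

Since $h-I$ is a nonzero integer matrix, $\|h-I\|\ge1$, and so $\|h\|\le2\|h-I\|$. With $c=\mu/(8K)$ we obtain

$$|uhv|\ge c\,\|h\|\qquad\text{for every new path label }h\ne I. \tag{3.2}$$

**Ping-pong.** Let $\mathrm{SL}_3(\mathbb Z)$ act on nonzero real row vectors. Put $c'=c/(4\|u\|)$. Choose $0<\rho<\|u\|$ so small that $\rho\|v\|\le c/2$ and $\rho\|v\|<c'(\|u\|-\rho)$. Define

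$$\begin{aligned}P'&=\{a(u+x):a\in\mathbb R\setminus\{0\},\ \|x\|\le\rho\},\\ P&=\{a(u+x):a\in\mathbb R\setminus\{0\},\ \|x\|\le\rho/2\},\\ Q&=\{y\neq0:|yv|\ge c'\|y\|\}.\end{aligned}$$

Then $P\subsetneq P'$ and $P'\cap Q=\emptyset$.

Take an integer $\ell\ge2/(c'\rho)$ and put $T=I+\ell vu$. Since $uv=0$, we have $T\in\mathrm{SL}_3(\mathbb Z)$ and $T^k=I+k\ell vu$. For $y\in Q$ and $k\ne0$,

$$yT^k=k\ell(yv)\Big(u+\frac{y}{k\ell(yv)}\Big)\in P.$$

So (2.1) holds. Finally, if $h$ satisfies (3.2) and $\|x\|\le\rho$, then

$$|(u+x)hv|\ge\tfrac c2\|h\|\ge c'\|(u+x)h\|.$$

Thus $P'h\subseteq Q$ for every new path label $h\ne I$.

By Lemma 2.1, the semigroup constructed there contains $I$ if and only if $w$ is solvable. The choices of $u,v,N,T$ were made once, independently of $w$. Only the generator belonging to the edge $q_7\to f$ depends on $w$, and it is computable from $w$. Lemma 3.1 completes the proof. ∎

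### 3.5 Proof of Theorem D

Delete $f$ from $\Gamma_w$ and use the original labels, denoted $g(e)$. For each vertex $\sigma$, choose a hyperbolic element of $\mathrm{SL}_2(\mathbb Z)$, so that all their eigenlines and those of $A,A_B,A_C$ are distinct. Conjugates of one hyperbolic element by suitable powers of a unipotent element will do.

Let $t_\sigma$ be the $N$-th power of the element chosen for $\sigma$, viewed in $\mathrm{SA}_2(\mathbb Z)$. Fix $N$ so large that Lemma 3.2 applies and $A,A_B,A_C$ together with the $t_\sigma$ are free generators. Let $S$ be the semigroup generated by the elements $t_\sigma g(e)t_\tau^{-1}$, for edges $e\colon\sigma\to\tau$.

Grouping a product of generators into maximal paths writes it as

$$t_{\sigma_1}g_1t_{\tau_1}^{-1}\cdots t_{\sigma_r}g_rt_{\tau_r}^{-1},\qquad\tau_i\ne\sigma_{i+1},$$

where $g_i$ labels a nonempty path from $\sigma_i$ to $\tau_i$. If $\sigma_i=\tau_i$, the linear part of $g_i$ is nontrivial. So no letter $t_\sigma^{\pm1}$ cancels in the linear part of the product.

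It follows that $t_{q_0}(\eta w(\lambda),I)\,t_{q_7}^{-1}\in S$ if and only if a single path from $q_0$ to $q_7$ has label $(\eta w(\lambda),I)$. By Lemma 3.2, this holds if and only if $w$ is solvable. ∎

## 4. Dimension two

Fix a prime $p$. Let $\nu$ be the $p$-adic valuation on $\mathbb P^1(\mathbb Q)=\mathbb Q\cup\{\infty\}$, with $\nu(0)=+\infty$ and $\nu(\infty)=-\infty$. Put $z=p^N$. The positive integer $N$ will be chosen in §4.3, and the formal languages defined before then do not depend on it.

### 4.1 Letters and blocks

We use six letters $S_b,J_b$, with $b\in\{-1,0,1\}$. They act on $\mathbb P^1(\mathbb Q)$ by

$$S_b(X)=z(X+b),\qquad J_b(X)=z\Big(\frac1{X-1}+b\Big).$$

In a word, the leftmost letter acts first. Directly from the definitions,

$$\nu(S_b(X))<N\iff\nu(X)<0,\qquad\nu(J_b(X))<N\iff\nu(X-1)>0. \tag{4.1}$$

Call $X$ *dead* if $\nu(X)>0$. By (4.1), every letter sends a dead point to a point of valuation at least $N$, which is again dead.

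For nonzero $X,Y\in\mathbb P^1(\mathbb Q)$, put $\delta(X,Y)=\nu(1/X-1/Y)$.

**Lemma 4.1.** *Suppose a letter sends nonzero points $X,Y$ to $X',Y'$, where $\delta(X,Y)>0$ and $\nu(Y')<N$. Then $\nu(X')<N$ and $\delta(X',Y')=\delta(X,Y)-N$.*

*Proof.* We have $1/X'=z^{-1}\varphi(1/X)$, where

$$\varphi(\xi)=\frac{\xi}{1+b\xi}\quad\text{for }S_b,\qquad\varphi(\xi)=\frac{1-\xi}{\xi+b(1-\xi)}\quad\text{for }J_b.$$

By (4.1) and the hypotheses, $1/X$ and $1/Y$ are both $\equiv0\pmod p$ in the first case, and both $\equiv1\pmod p$ in the second. At both points, the numerator of $\varphi$ is divisible by $p$ and the denominator is a $p$-adic unit. This gives $\nu(X')<N$. Since $\varphi$ has determinant $\pm1$, it also preserves the valuation of the difference of the two points. ∎

A *block* is a word $J_{b_j}S_{b_{j-1}}\cdots S_{b_1}$ with $j\ge1$. We denote it by $[j;E]$, where $E=\sum_{i=1}^jb_iz^i$ is regarded as a formal polynomial. It acts by

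$$X\longmapsto\frac{z^j}{X-1}+E.$$

The block *succeeds* on $X$ if $\nu(X-1)=Nj$, or equivalently if its output has valuation $0$. Otherwise it *fails*. By (4.1), once a block fails, every point produced by the letters of later blocks has valuation at least $N$.

We define three kinds of languages.

**Tests.** For $d\in\{2,3\}$, the language $\mathrm{Test}(d)$ consists of the words $[j;z^j]\,[j';z^{j'}]$ with $d\nmid j$.

**Stopping.** The language $\mathrm{Stop}$ consists of the words $[j;0]\,[1;0]$.

**Multiplication by $(k-1)/k$.** For $2\le k\le5$, the language $\mathrm{Mul}(k)$ consists of the words

$$[e_k;\,z^{e_1}+\dots+z^{e_k}]\quad[a;\,z^a]\quad[j;\,-z^{f_1}-\dots-z^{f_{k-2}}]\quad[j';\,z^{j'}]$$

such that $0<e_1<\dots<e_k$ and $0<f_1<\dots<f_{k-2}\le j$, and such that for some $\rho\not\equiv0\pmod7$,

$$e_i\equiv i\rho,\qquad f_i\equiv i\rho,\qquad j\equiv k\rho,\qquad j'\equiv(k-1)\rho\pmod7.$$

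These languages are regular. Indeed, each block has a prescribed number of nonzero subscripts, and the remaining conditions concern its first letter, and lengths and positions modulo fixed integers. Every word in them has an even number of blocks.

The point $1+z^m$ represents the integer $m\ge1$. Starting from this point, both blocks of a test succeed exactly when $j=j'=m$, and each then returns $1+z^m$. The first block of a stop word succeeds exactly when $j=m$. It then produces $1$, which the second block sends to $\infty$.

**Lemma 4.2.** *Apply a word of $\mathrm{Mul}(k)$ to $1+z^m$.*

(a) *If all four blocks succeed, then $k\mid m$ and the output is $1+z^{m(k-1)/k}$.*

(b) *If $k\mid m$ and $7\nmid m$, then all four blocks succeed for some word of $\mathrm{Mul}(k)$.*

(c) *After any initial sequence of successful blocks, the current point $X$ satisfies $\nu(X-1)\in N\mathbb Z$.*

*Proof.* The first block succeeds exactly when $e_k=m$. Its output is then $W=1+z^{e_1}+\dots+z^{e_k}$.

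The second block succeeds exactly when $a=e_1$. Its output is then

$$\frac{z^a}{W-1}+z^a=\frac WV,\qquad\text{where }V=\sum_{i=1}^kz^{e_i-a}.$$

Here $V$ is a $p$-adic unit, and

$$W-V=\sum_{i=1}^{k-1}\big(z^{e_i}-z^{e_{i+1}-a}\big)+z^m.$$

Both exponents in the $i$-th bracket are congruent to $i\rho$ modulo $7$, while $m\equiv k\rho$. These $k$ classes are distinct, so cancellation can occur only within a bracket. Hence $\nu(W/V-1)$ is $N$ times the least surviving exponent.

If some bracket is nonzero, that exponent is smaller than $m$. It then belongs to a bracket, so it is not congruent to $j$. Therefore the third block succeeds exactly when all brackets vanish and $j=m$. In that case $e_i=ia$ for all $i$, so $m=ka$ and $W-V=z^m$. The output is

$$V-\sum_{i=1}^{k-2}z^{f_i}=1+\sum_{i=1}^{k-2}\big(z^{ia}-z^{f_i}\big)+z^{(k-1)a}.$$

By the same argument, the fourth block succeeds exactly when $f_i=ia$ for all $i$ and $j'=(k-1)a$. Its output is then $1+z^{(k-1)a}$.

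This proves (a) and (c). For (b), use these values with $a=\rho=m/k$. ∎

### 4.2 Simulating a counter machine

Let $\mathcal M$ be a two-counter machine. Each transition increments a counter, decrements a positive counter, or tests a counter for zero. It is undecidable whether a given $\mathcal M$, started with both counters zero, reaches its halting state [Min]. We may assume that its control graph has a path from the initial state to the halting state.

Following Minsky, we store the counters as the exponents of $2$ and $3$ in an integer $m$. Assign a language to each transition.

| Transition | Language | Effect |
|---|---|---|
| increment counter 1 | $\mathrm{Mul}(5)\,\mathrm{Mul}(2)$ | $m\mapsto2m/5$ |
| increment counter 2 | $\mathrm{Mul}(5)\,\mathrm{Mul}(4)$ | $m\mapsto3m/5$ |
| decrement counter 1 | $\mathrm{Mul}(2)$ | $m\mapsto m/2$ |
| decrement counter 2 | $\mathrm{Mul}(3)\,\mathrm{Mul}(2)$ | $m\mapsto m/3$ |
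| counter 1 is zero | $\mathrm{Test}(2)$ | checks $2\nmid m$ |
| counter 2 is zero | $\mathrm{Test}(3)$ | checks $3\nmid m$ |

Substitute these languages into the set of control paths from the initial state to the halting state. Call the result $\mathcal L_0$, and put

$$\mathcal L=\mathrm{Test}(2)\;\mathrm{Test}(3)\;\mathcal L_0\;\mathrm{Stop}.$$

This is a nonempty regular language, computable from $\mathcal M$.

**Lemma 4.3.** *Let $X_0$ be $1$ or $1+z^m$ with $m\ge1$. Let $X_0,X_1,\dots,X_L$ be its orbit, letter by letter, under a word of $\mathcal L$.*

(a) *No $X_i$ satisfies $0<\nu(X_i)<N$.*

(b) *If $X_L$ is not dead, then $\mathcal M$ halts.*

(c) *If $\mathcal M$ halts, then $X_L=\infty$ for some $X_0=1+z^m$ and some word of $\mathcal L$.*

*Proof.* (a) Consider a block all of whose predecessors succeeded. By Lemma 4.2 and the paragraph before it, its input $X$ satisfies $\nu(X-1)\in N\mathbb Z\cup\{+\infty\}$. After $i$ letters of this block, the point is $z^i/(X-1)$ plus an element of $z\mathbb Z$. Its valuation is therefore at most $0$ or at least $N$. This covers all blocks up to and including the first failing one. In later blocks, all valuations are at least $N$.

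(b) Every block except possibly the last must succeed. In particular, $X_0\ne1$. The first two tests show that both counters start at zero. By Lemma 4.2(a) and the description of the tests, every transition on the control path is legal and is performed correctly. So $\mathcal M$ halts.

(c) Take $m=5^r$, where $r$ is the number of increments in the halting run. Along the run, all required divisibilities hold and the represented integer stays prime to $7$. Apply Lemma 4.2(b), and finish with the stop word of the correct length. ∎

### 4.3 From an orbit to a matrix identity

Take a nondeterministic automaton for $\mathcal L$ without empty transitions, with one initial state $\iota$ and one final state $f$. We require every state to lie on an accepting path. Label each transition by the map of its letter. Add three vertices $\alpha,\beta,\gamma$ and the following edges.

| Edge | Map |
|---|---|
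| loops at $\alpha$ | $X\mapsto X/z-d$, for each integer $d$ with $-z<d<z$ |
| $\alpha\to\beta$ | $X\mapsto X$ |
| loop at $\beta$ | $X\mapsto zX$ |
| $\beta\to\gamma$ | $X\mapsto1-1/X$ |
| loop at $\gamma$ | $X\mapsto zX$ |
| $\gamma\to\iota$ | $X\mapsto1+zX$ |

Number the vertices $0,\dots,M$, with $\alpha=0$ and $f=M$. The number $M$ does not depend on $N$. Now set

$$N=4M+2,\qquad n_\sigma=2\sigma+2\quad(\sigma<M),\qquad n_M=2.$$

All $n_\sigma$ lie strictly between $0$ and $N/2$, so $n_\tau\not\equiv-n_\sigma\pmod N$ for all $\sigma,\tau$. They are pairwise distinct, except that $n_\alpha=n_f$.

**Lemma 4.4.** *If $\mathcal M$ halts, some path from $\alpha$ to $f$ acts as the identity on $\mathbb P^1(\mathbb Q)$.*

*Proof.* Take $m$ and a word of length $L$ from Lemma 4.3(c). Follow the edge $\beta\to\gamma$, then $m-1$ loops at $\gamma$, then the edge $\gamma\to\iota$. This acts by

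$$X\longmapsto1+z^m-z^m/X. \tag{4.2}$$

Continue along an accepting path for the word, and let $g$ be the composite map. Then $g(\infty)=\infty$.

Each edge used is represented by an integer matrix of determinant $1$, $z$ or $-z$. The last case occurs exactly for the letters $J_b$, and hence an even number of times. So $g$ is represented by a triangular integer matrix whose determinant is a power of $p$. Therefore

$$g(X)=p^cX+y,\qquad c\in\mathbb Z,\quad y\in\mathbb Z[1/p].$$

The map (4.2) sends $0$ to $\infty$, and the word begins with a letter $J_b$. By (4.1), $y=g(0)$ has valuation at least $N$. Thus $y\in z\mathbb Z$.

To find $c$, take $X\in\mathbb Q$ with $\nu(X)$ very negative. No point in the orbit of $1+z^m$ under the word is dead, since that orbit ends at $\infty$. So (4.2) and Lemma 4.1 give

$$\delta(g(X),\infty)=\delta(X,\infty)+Nm-NL.$$

The left side also equals $\delta(X,\infty)-c$. Hence $g(X)=z^rX+y$ with $r=L-m$.

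Write $y=\sum_{i=1}^nd_iz^i$ with $|d_i|<z$, padding with zeros so that $n\ge r$. The loops $d_1,\dots,d_n$ at $\alpha$ act by $X\mapsto(X-y)/z^n$. After a further $n-r$ loops at $\beta$, the composite is $X\mapsto(X-y)/z^r$, which is $g^{-1}$. Continuing along the path for $g$ gives the identity. ∎

**Lemma 4.5.** *Suppose some nonempty path from $\sigma$ to $\tau$ sends a point of valuation $n_\sigma$ to a point of valuation $n_\tau$. Then $\mathcal M$ halts.*

*Proof.* The starting point is dead. If $\sigma$ were a state of the automaton, the final valuation would be at least $N$. So $\sigma\in\{\alpha,\beta,\gamma\}$.

*Step 1: the path enters the automaton.* A loop at $\alpha$ lowers any valuation smaller than $N$ by exactly $N$. The loops at $\beta$ and $\gamma$ raise valuations by $N$.

Suppose $\tau\in\{\alpha,\beta,\gamma\}$. If the path avoids the edge $\beta\to\gamma$, its final valuation is congruent to $n_\sigma$ modulo $N$, so $\tau=\sigma$. The path then consists of loops at one vertex and changes the valuation, a contradiction. If the path uses $\beta\to\gamma$, its final valuation is congruent to $0$ or $-n_\sigma$, again a contradiction.

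So the path enters the automaton at $\iota$. The current point at that moment is $Y_0=X_0+\theta$, where

$$\begin{cases}X_0=1+z^m\text{ with }m\ge1,\quad\nu(\theta)\equiv-n_\sigma\pmod N,&\text{if }\sigma\in\{\alpha,\beta\},\\ X_0=1,\quad\nu(\theta)\equiv n_\gamma\pmod N,&\text{if }\sigma=\gamma.\end{cases} \tag{4.3}$$

The path then reads a prefix, of some length $L$, of a word of $\mathcal L$. Let $X_i$ and $Y_i$ be the images of $X_0$ and $Y_0$ after $i$ letters.

*Step 2: the two orbits start close together.* Since $\nu(X_0)=0\neq\nu(\theta)$, the point $Y_0$ is not dead. So $L\ge1$. Since $\nu(Y_L)=n_\tau<N$, none of $Y_0,\dots,Y_{L-1}$ is dead. The first letter is some $J_b$, so (4.1) gives $\nu(Y_0-1)>0$. Thus $X_0$ and $Y_0$ are both congruent to $1$ modulo $p$, and

$$\Delta:=\delta(X_0,Y_0)=\nu(\theta)>0,\qquad N\nmid\Delta.$$

*Step 3: they separate exactly at the last letter.* Let $i\le L$ be maximal with $\Delta-N(i-1)>0$. Repeated use of Lemma 4.1 gives

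$$\delta(X_i,Y_i)=\Delta-Ni,\qquad\nu(X_i)<N.$$

By Lemma 4.3(a), we in fact have $\nu(X_i)\le0$, that is, $\nu(1/X_i)\ge0$.

If $\Delta-Ni>0$, then $i=L$ by maximality, and $\nu(1/Y_L)\ge0$. This contradicts $\nu(Y_L)=n_\tau>0$. Hence $\Delta-Ni<0$, and so $\nu(Y_i)=Ni-\Delta>0$. Thus $Y_i$ is dead, which forces $i=L$.

We have shown that $X_L$ is not dead and that $n_\tau\equiv-\Delta\pmod N$. By (4.3), this congruence excludes $\sigma=\gamma$, and otherwise gives $n_\tau=n_\sigma$. As $\tau\ne\sigma$, we must have $\sigma=\alpha$ and $\tau=f$. The word read therefore belongs to $\mathcal L$, and Lemma 4.3(b) shows that $\mathcal M$ halts. ∎

### 4.4 Proof of Theorem B

Let $G=\mathrm{PSL}_2(\mathbb Z[1/p])$ act faithfully on the right on $\mathbb P^1(\mathbb Q)$, through row vectors $(X,1)$.

**Relabelling.** Every word of $\mathcal L$ contains an even number of letters $J_b$, and every state lies on an accepting path. So the parity of the number of such letters on a path from $\iota$ to a state $\sigma$ depends only on $\sigma$. Put $\chi_\sigma=1$ if it is even and $\chi_\sigma=-1$ if it is odd. Put $\chi_\alpha=\chi_\beta=\chi_\gamma=1$.

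Define $c_\sigma(X)=\chi_\sigma p^{n_\sigma}X$, and note that $c_\alpha=c_f$. Replace the map $g$ on each edge $\sigma\to\tau$ by

$$X\longmapsto c_\tau^{-1}\big(g(c_\sigma(X))\big).$$

Since $N$ and all $n_\sigma$ are even, this map is represented by a matrix over $\mathbb Z[1/p]$ of determinant $p^{2k}$ for some $k\in\mathbb Z$. It therefore belongs to $G$.

**Ping-pong.** Put

$$P'=\{X:\nu(X)=0\},\qquad Q=\mathbb P^1(\mathbb Q)\setminus P',\qquad P=\{X:\nu(X-1)\ge2\}.$$

We have $P\subsetneq P'$, as the point $1+p$ shows. Let

$$\psi(X)=\frac{X-1}{X-1-p^2},\qquad T(X)=\psi^{-1}\big(p^2\psi(X)\big).$$

The map $\psi$ comes from $\mathrm{GL}_2(\mathbb Z[1/p])$, so $T\in G$. Every $X\notin P$ satisfies $\nu(\psi(X))=0$. For such $X$ and $k\ne0$, we get $\nu(\psi(T^k(X)))=2k\ne0$, so $T^k(X)\in P$. Hence (2.1) holds.

If $\mathcal M$ halts, Lemma 4.4 gives a path from $0$ to $M$ with new label $1$. If $\mathcal M$ does not halt, Lemma 4.5 shows that the new label of every nonempty path maps $P'$ into $Q$. Lemma 2.1 thus gives a finite set $\mathcal G\subset G$, computable from $\mathcal M$, with

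$$1\in\langle\mathcal G\rangle\iff\mathcal M\text{ halts}.$$

Finally, lift each generator to $\mathrm{SL}_2(\mathbb Z[1/p])$. A word is trivial in $G$ exactly when its lift is $\pm I$, and $(-I)^2=I$. So the lifted semigroup contains $I$ if and only if $\mathcal M$ halts. ∎

## 5. What remains open

We do not settle *subgroup* membership in $\mathrm{SL}_3(\mathbb Z)$ or $\mathrm{GL}_2(\mathbb Q)$. Both proofs need the edges to be directed. If edges could be traversed backwards, the coefficients in Lemma 3.3 would be unbounded, and dead points in §4 could be revived.
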